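\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[margin=28mm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,dsfont}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\mfH}{\mathfrak{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\one}{\mathds{1}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dv}{\operatorname{div}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\GP}{\mathrm{GP}}
\newcommand{\ac}{\alpha_{\mathrm{c}}}
\newcommand{\dd}{\,\mathrm{d}}
\allowdisplaybreaks

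\title[Gross--Pitaevskii theory for 2D attractive Bose gases]{Derivation of Gross--Pitaevskii theory for two-dimensional attractive Bose gases up to the collapse threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine when a two-dimensional gas of $N$ bosons, with a possibly attractive mean-field interaction of range $\ell_N=e^{-\alpha N+o(N)}$, is stable of the second kind. Stability holds along every such sequence $\ell_N\to0$ if and only if the potential $w$ is Hartree stable and $a=\int w>-(1/a^*+\alpha/4\pi)^{-1}$, where $a^*$ is the Gagliardo--Nirenberg constant. In this whole range we prove, for trapped systems, Bose--Einstein condensation and the convergence of the energy per particle to that of a Gross--Pitaevskii functional with coupling $a/(1+a\alpha/4\pi)$. Beyond the threshold we compute the exponential rate at which the energy diverges. Earlier derivations for attractive potentials were confined to $\alpha=0$.
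\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the ground state of $N$ bosons in the plane with Hamiltonian
\begin{equation}\label{eq:H}
H_N=\sum_{i=1}^N h_{i}+\frac1{N-1}\sum_{1\le i<j\le N}w_N(x_i-x_j),\qquad h=(-\mathbf i\nabla+\mathbf A)^2+V,
\end{equation}
on the space $\mfH^N=L^2_{\mathrm{sym}}(\R^{2N})$. Our standing hypotheses are as follows.

\begin{assumption}\label{ass}
The pair potential is
\[
w_N=\ell_N^{-2}w(\cdot/\ell_N),
\]
where $w\in L^1(\R^2)\cap L^{1+\eta}(\R^2)$, $\eta>0$, is a fixed real and even function. The range $\ell_N>0$ tends to zero, and the \emph{exponent}
\[
\alpha=\lim_{N\to\infty}\frac1N\log\frac1{\ell_N}\in[0,\infty]
\]
exists. The external fields satisfy $\mathbf A\in L^2_{\mathrm{loc}}(\R^2;\R^2)$ and $0\le V\in L^1_{\mathrm{loc}}(\R^2)$.
\end{assumption}

The interaction is infinitesimally form bounded, and $H_N$ is understood as a Friedrichs extension. We call $V$ \emph{trapping} if $V(x)\to\infty$ as $|x|\to\infty$. The scalings $\ell_N=N^{-\beta}$ and $\ell_N=e^{-N^\kappa}$ with $\kappa<1$ all have $\alpha=0$, whereas $\kappa=1$ gives $\alpha=1$ and $\kappa>1$ gives $\alpha=\infty$.

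The energy per particle of a product state $u^{\otimes N}$ converges to the non-linear Schr\"odinger (NLS) functional
\begin{equation}\label{eq:nls}
\langle u,hu\rangle+\frac a2\int_{\R^2}|u|^4,\qquad a=\int_{\R^2}w .
\end{equation}
When $\alpha>0$, which we call the \emph{Gross--Pitaevskii regime}, product states miss the leading order. Indeed, the zero-energy scattering solution of a pair behaves like $1+\frac{a}{4\pi N}\log(|x|/\ell_N)$, so it changes by $a\alpha/4\pi$ between the range of the potential and the size of the trap. This suggests replacing \eqref{eq:nls} by
\begin{equation}\label{eq:GP}
\cE^\GP[u]=\langle u,hu\rangle+\frac{a_\alpha}2\int_{\R^2}|u|^4,\qquad a_\alpha=\frac{a}{1+a\alpha/4\pi},
\end{equation}
with $a_\infty=0$ when $a>0$. Correlations thus weaken a repulsion but strengthen an attraction. That an exponential scaling should shift the coupling was remarked in \cite{CH}, and a scale-dependent coupling of this form underlies the theory of boson droplets of Hammer and Son \cite{HS}. For repulsive interactions, two-dimensional Gross--Pitaevskii theory was derived by Lieb, Seiringer and Yngvason \cite{LSY}; see also \cite{CCS}.

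If $w$ has a negative part, the first question is whether the system is stable of the second kind, that is, whether
\begin{equation}\label{eq:stab}
H_N\ge -CN.
\end{equation}
There are two obstructions. Let $a^*\approx11.70$ be the best constant \cite{W} in the Gagliardo--Nirenberg inequality
\begin{equation}\label{eq:GN}
\|\nabla u\|_2^2\|u\|_2^2\ge\frac{a^*}2\|u\|_4^4,\qquad u\in H^1(\R^2).
\end{equation}
First, the gas may collapse on the scale $\ell_N$. This is governed by
\[
\theta(w)=\sup_{0\ne u\in H^1(\R^2)}\frac{-\iint w(x-y)|u(x)|^2|u(y)|^2\dd x\dd y}{2\|u\|_2^2\|\nabla u\|_2^2}.
\]
Following Lewin, Nam and Rougerie \cite{LNR16}, we call $w$ \emph{Hartree stable} if $\theta(w)<1$. Dilations, Young's inequality and \eqref{eq:GN} give
\begin{equation}\label{eq:theta}
\theta(w_N)=\theta(w),\qquad \frac{a_-}{a^*}\le\theta(w)\le\frac{\|w_-\|_1}{a^*},\qquad |\theta(w)-\theta(w')|\le\frac{\|w-w'\|_1}{a^*},
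\end{equation}
where $t_-=\max(-t,0)$. Second, the gas may collapse on a much larger scale because $a_\alpha$ has reached $-a^*$. This happens at the exponent
\[
\ac=4\pi\Big(\frac1{|a|}-\frac1{a^*}\Big)\quad\text{if }a<0,\qquad \ac=\infty\quad\text{if }a\ge0 .
\]

Stability and convergence to \eqref{eq:nls} were proved in \cite{LNR16} for Hartree stable potentials and $\ell_N=N^{-\beta}$ with $\beta$ small. Under the stronger condition $\int w_-<a^*$, the admissible range was enlarged in \cite{LNR17}, then to $\beta<1$ by Nam and Rougerie \cite{NR}, and finally to all $\beta>0$ and to $\ell_N=e^{-N^\kappa}$, $\kappa<1$, by Junge and Visconti \cite{JV}. To our knowledge, the last result is the best available for \eqref{eq:H}. It has since been used by Reichmann \cite{R} for the dynamics, and by Frank and Seiringer \cite{FS} to prove the Hammer--Son law for untrapped bosons with point interactions (see also \cite{LW}).

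Here we show that the two obstructions above are the only ones. We prove \eqref{eq:stab} and derive \eqref{eq:GP} whenever $\theta(w)<1$ and $\alpha<\ac$, and we show that neither condition can be relaxed, even to an equality. Already for $\alpha=0$ this improves on \cite{JV}, since it covers every subexponential scaling and every Hartree stable potential.

\section{Main result}

\subsection{Notations}

We write $D=\nabla+\mathbf i\mathbf A$ and denote by $B_r$ the open disc of radius $r$ centred at the origin. A \emph{wavefunction} is a normalised $\Psi\in\mfH^N$ such that $D_1\Psi$ and $V(x_1)^{1/2}\Psi$ are square integrable. Recall that smooth compactly supported functions are dense in this form domain \cite{S}. The reduced density matrices $\gamma_\Psi^{(j)}$ have trace one, and $\langle\cdot\rangle_\Psi$ is the expectation in $\Psi$. We set
\[
\cE_N^w[\Psi]=\frac{\langle H_N\rangle_\Psi}{N}=\langle h_1\rangle_\Psi+\frac12\langle w_N(x_1-x_2)\rangle_\Psi,\qquad K=K[\Psi]=1+\langle h_1\rangle_\Psi,
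\]
and
\[
I_W(\rho)=\iint W(x-y)\rho(x)\rho(y)\dd x\dd y,\qquad\text{so that}\quad |I_W(\rho)|\le\|W\|_1\|\rho\|_2^2 .
\]
We fix a radial non-increasing $\chi\in C_c^\infty(B_1)$ with $\chi=1$ on $B_{1/2}$, and put
\[
U(x)=\frac{|\nabla\chi(x)|}{2\pi|x|},\qquad U_r=r^{-2}U(\cdot/r).
\]
Then $U_r$ is a bounded probability density supported in $B_r$. Constants $C,c>0$ never depend on $N$ or on the wavefunction.

If $\gamma\ge0$ is a trace-class operator on $L^2(\R^2)$ with density $\rho_\gamma$, the diamagnetic inequality and the convexity inequality for gradients \cite[Theorems 7.21 and 7.8]{LL} give $\|\nabla\sqrt{\rho_\gamma}\|_2^2\le\Tr h\gamma$. Hence, if $\Tr\gamma\le1$,
\begin{equation}\label{eq:HO}
\|\rho_\gamma\|_2^2\le C\,(\Tr\gamma)(\Tr h\gamma),\qquad \Tr h\gamma+\tfrac12I_W(\rho_\gamma)\ge(1-\theta(W))\Tr h\gamma .
\end{equation}
We shall also use the inequality $\|u\|_{2q}\le C_q\|u\|_2^{1/q}\|\nabla u\|_2^{1-1/q}$, $1\le q<\infty$. Apply it to $\sqrt\rho$ and to $\sqrt\rho-\sqrt{\rho(\cdot+s)}$, where $\rho\ge0$ and $\int\rho\le1$. This yields
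\begin{equation}\label{eq:transl}
\|\rho\|_q\le C_q\|\nabla\sqrt\rho\|_2^{2-2/q},\qquad \|\rho-\rho(\cdot+s)\|_q\le C_q|s|^{1/q}\|\nabla\sqrt\rho\|_2^{2-1/q}.
\end{equation}

\subsection{Statement of the main result}

Let
\[
e_N=\inf_\Psi\cE_N^w[\Psi],\qquad e^\GP=\inf_{\|u\|_2=1}\cE^\GP[u].
\]

\begin{theorem}[Convergence to Gross--Pitaevskii theory]\label{th:main}
Let Assumption~\ref{ass} hold and let $\theta(w)<1$. Suppose that either
\begin{enumerate}
\item[(i)] $\alpha<\ac$, or
\item[(ii)] $\alpha=\infty$, $a>0$, and $w_-$ is bounded and compactly supported.
\end{enumerate}
Then there are $c,C>0$ such that, for all $N\ge2$,
\begin{equation}\label{eq:coercive}
\boxed{H_N\ge c\sum_{i=1}^Nh_i-CN.}
\end{equation}
If in addition $V$ is trapping, then
\[
\boxed{\lim_{N\to\infty}e_N=e^\GP.}
\]
In that case, let $\Psi_N$ be wavefunctions with $\cE_N^w[\Psi_N]-e_N\to0$. There are a subsequence and a Borel probability measure $\mu$, concentrated on the minimisers of $\cE^\GP$, for which
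\begin{equation}\label{eq:BEC}
\Tr\Big|\gamma_{\Psi_N}^{(j)}-\int|u^{\otimes j}\rangle\langle u^{\otimes j}|\dd\mu(u)\Big|\to0\qquad\text{for all }j\ge1 .
\end{equation}
When the minimiser is unique up to a phase, no subsequence is needed.
\end{theorem}

\begin{theorem}[Collapse]\label{th:collapse}
Let Assumption~\ref{ass} hold.
\begin{enumerate}
\item[(a)] If $\theta(w)>1$, or if $\theta(w)=1$, $a>-a^*$ and $N\ell_N^2\to0$, then $e_N\to-\infty$.
\item[(b)] If $\alpha>\ac$, then $e_N\to-\infty$. If moreover $\theta(w)<1$, then
\[
\boxed{\lim_{N\to\infty}\frac1N\log|e_N|=2(\alpha-\ac).}
\]
\item[(c)] Let $0\le\alpha<\infty$. Stability of the second kind holds for every sequence $\ell_N\to0$ with exponent $\alpha$ if and only if $\theta(w)<1$ and $\alpha<\ac$.
\end{enumerate}
\end{theorem}

\noindent\textit{Remarks.}
\begin{enumerate}
\item For finite $\alpha$, condition (i) reads
\begin{equation}\label{eq:open}
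a>-\Big(\frac1{a^*}+\frac\alpha{4\pi}\Big)^{-1}.
\end{equation}
For $\ell_N=e^{-N}$ and $w\le0$, the critical value of $\int w_-$ is therefore about $6.06$, rather than $11.70$. In particular, the statement of \cite{JV} becomes false at $\kappa=1$.

\item By \eqref{eq:theta}, the hypothesis $\int w_-<a^*$ implies Hartree stability. The converse fails: if $\hat w\ge0$, then $\theta(w)=0$, however large $\int w_-$ is.

\item The repulsive Gross--Pitaevskii regime is usually written without the factor $(N-1)^{-1}$ in \eqref{eq:H}. This is not possible once $\theta(w)>0$, and so whenever $a<0$, because product states on the scale $\ell_N$ would then collapse.

\item Let $E_N$ be the bottom of the spectrum of $\sum_i-\Delta_i+(N-1)^{-1}\sum_{i<j}w(x_i-x_j)$, with $\theta(w)<1$ and $a<0$. Rescaling Theorem~\ref{th:collapse}(b) gives
\[
\lim_{N\to\infty}\frac1N\log|E_N|=\frac{8\pi}{a^*}-\frac{8\pi}{|a|}.
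\]
The constant $8\pi/a^*$ is the one predicted in \cite{HS} and established in \cite{FS}. There the coupling is sent to zero before $N\to\infty$, while here it is of order $1/N$.

\item We do not classify individual sequences $\ell_N$ in the borderline cases, namely $\alpha=\ac$ (which includes $a=0$, $\alpha=\infty$) and $\theta(w)=1$ with $N\ell_N^2\not\to0$. For $\alpha=\infty$ and $a>0$, we treat only the negative parts allowed in (ii).
\end{enumerate}

\subsection{Strategy of the proof}

The main task is the lower bound. Since no bound on $K$ is known beforehand, every error has to be $o(1)K$, uniformly in $\Psi$. The difficulty is that $K$ may be dominated by unlikely configurations in which part of the gas has contracted to an unknown scale. In \cite{JV} all scales are handled at once through a decomposition in energy shells and a quantitative quantum de Finetti theorem. We use neither. Instead, we freeze the positions of a few particles and read the relevant scale from them.

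Regard $|\Psi|^2$ as a probability density, with probability $\P$ and expectation $\E$. Given $k<N$, let $Y=Y_k=(x_{N-k+1},\dots,x_N)$ and $n=N-k$. Almost surely,
\[
\Psi_Y=\Psi(\cdot,Y)/\|\Psi(\cdot,Y)\|_2\in\mfH^{n}
\]
is a wavefunction. We write $\langle\cdot\rangle_Y$ for its expectation, $\gamma_Y$ for its one-body density matrix, $\rho_Y$ for the density of $\gamma_Y$, and $K_Y=1+\Tr h\gamma_Y$. By Fubini's theorem,
\[
\E\gamma_Y=\gamma_\Psi^{(1)},\qquad \E K_Y=K,\qquad \cE_N^w[\Psi]=\E\big\langle h_1+\tfrac12w_N(x_1-x_2)\big\rangle_Y\quad(n\ge2).
\]
For a suitable $k$, conditioning makes the remaining particles almost pairwise independent. This is the pinning argument of Montanari \cite{M} and of Raghavendra and Tan \cite{RT}, which is also behind the de Finetti theorem of \cite{BH}. We run it with the $L^2$ norm of the density in place of the entropy, because the square of that norm scales like the kinetic energy.

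\begin{lemma}[Conditioning]\label{lem:cond}
Let $N\ge16$ and $1\le m\le\sqrt N$. For every wavefunction $\Psi\in\mfH^N$ there is an integer $k\in[m,2\sqrt N]$ such that, with $Y=Y_k$,
\[
\Big|\E\big[\langle W_Y(x_1-x_2)\rangle_Y-I_{W_Y}(\rho_Y)\big]\Big|\le CN^{-1/4}K^{1/2}\big(\E\|W_Y\|_2^2\big)^{1/2}
\]
for every measurable family of real potentials $W_Y$ with $\E\|W_Y\|_2^2<\infty$.
\end{lemma}

The potential $w_N$ is far too singular for this lemma. We therefore spend the high-energy part of $h$ to replace it with a soft potential of range $R$. This is in the spirit of Dyson's lemma \cite{D} and of its version with a momentum cut-off \cite{LSS}, but no sign condition on $w$ is needed. The price is a three-body term involving
\[
T_{ijl}=\frac1{|x_i-x_j||x_i-x_l|}+\frac1{|x_j-x_i||x_j-x_l|}+\frac1{|x_l-x_i||x_l-x_j|}.
\]

\begin{proposition}[Scattering estimate]\label{prop:dyson}
Let $w$ be bounded and compactly supported, assume \textup{(i)} or \textup{(ii)}, and let $m=m_N\to\infty$. There is a sequence $g_N\to a_\alpha$ with the following property. If $N$ is large, $N-2\sqrt N\le n\le N$, $m\ell_N\le R\le1$ and $P=\one_{\{h\le L\}}$ with $L>0$, then every wavefunction $\Phi\in\mfH^n$ satisfies
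\begin{align*}
\big\langle h_1+\tfrac12w_N(x_1-x_2)\big\rangle_\Phi&\ge\big\langle h_1P_1+\tfrac12g_NU_R(x_1-x_2)\big\rangle_\Phi\\
&\quad-C\big\langle T_{123}\one_{\{T_{123}>R^{-2}\}}\big\rangle_\Phi-CR^{1/2}L^{3/8}K[\Phi]^{7/8}.
\end{align*}
\end{proposition}

For a radius $R$ fixed in advance, the three-body term can be comparable to the kinetic energy. Our main technical estimate says that it becomes small when $R$ is chosen below the size of the tightest triple among the frozen particles.

\begin{lemma}[Three-body estimate]\label{lem:three}
Let $3\le m\le N-3$, and let $\cT$ be the maximum of $T_{ijl}$ over $N-m<i<j<l\le N$. For every wavefunction $\Psi\in\mfH^N$,
\[
\E\cT\le Cm^3K\qquad\text{and}\qquad\E\big[T_{123}\one_{\{T_{123}>\cT\}}\big]\le Cm^{-1/2}K .
\]
\end{lemma}

The matching upper bound comes from a Jastrow-type factor expanded to first order.

\begin{lemma}[Trial state]\label{lem:trial}
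Let $0<\alpha\le\infty$, $t\in\R$, and $u\in C_c^\infty(\R^2)$ with $\|u\|_2=1$. There are wavefunctions $\Psi_N$, each the product of $u^{\otimes N}$ and a real function, such that
\[
\lim_{N\to\infty}\cE_N^w[\Psi_N]=\langle u,hu\rangle+\frac12\Big(at^2+\frac{4\pi}\alpha(1-t)^2\Big)\|u\|_4^4 .
\]
\end{lemma}

\noindent\textbf{Organisation of the paper.}
Sections~\ref{sec:main} and~\ref{sec:collapse} deduce Theorems~\ref{th:main} and~\ref{th:collapse} from these four statements. Proposition~\ref{prop:dyson} and Lemmas~\ref{lem:cond} and~\ref{lem:trial} are proved in Section~\ref{sec:aux}, and Lemma~\ref{lem:three} in Section~\ref{sec:three}.

\section{Proof of Theorem~\ref{th:main}}\label{sec:main}

Under (i) or (ii) we have $a_\alpha>-a^*$. Under (i) we also have $\alpha<\infty$ and $1+a\alpha/4\pi>0$.

\medskip
\noindent\textbf{Step 1: bounded potentials with compact support.}
Let $w$ be such a potential, let $N$ be large, and let $\Psi$ be any wavefunction. Put
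\[
m=\big\lfloor\min(N,\ell_N^{-1})^{1/12}\big\rfloor,
\]
which tends to infinity, and take $Y=Y_k$ from Lemma~\ref{lem:cond}. As $k\ge m$, the quantity $\cT$ of Lemma~\ref{lem:three} is a function of $Y$. Define
\[
R_Y=(m^3K_Y+\cT)^{-1/2},\qquad P_Y=\one_{\{h\le mK_Y\}},\qquad
W_Y=\begin{cases}g_NU_{R_Y}&\text{if }R_Y\ge m\ell_N,\\ w_N&\text{if }R_Y<m\ell_N.\end{cases}
\]
Then
\begin{equation}\label{eq:R}
R_Y\le m^{-3/2}K_Y^{-1/2},\qquad \E R_Y^{-2}\le Cm^3K,\qquad \|W_Y\|_1\le C,\qquad\|W_Y\|_2\le CmR_Y^{-1}.
\end{equation}
If $R_Y\ge m\ell_N$, Proposition~\ref{prop:dyson} applied to $\Psi_Y$ gives
\begin{align*}
\big\langle h_1+\tfrac12w_N(x_1-x_2)\big\rangle_Y&\ge\Tr(hP_Y\gamma_Y)+\tfrac12\langle W_Y(x_1-x_2)\rangle_Y\\
&\quad-C\big\langle T_{123}\one_{\{T_{123}>\cT\}}\big\rangle_Y-Cm^{-3/8}K_Y .
\end{align*}
If $R_Y<m\ell_N$, the same inequality holds simply because $h\ge hP_Y$. We take the expectation and use Lemmas~\ref{lem:cond} and~\ref{lem:three}. By \eqref{eq:R}, the error in Lemma~\ref{lem:cond} is at most $Cm^{5/2}N^{-1/4}K\le Cm^{-1/2}K$. Hence
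\begin{equation}\label{eq:step1}
\cE_N^w[\Psi]\ge\E\big[\Tr(hP_Y\gamma_Y)+\tfrac12I_{W_Y}(\rho_Y)\big]-Cm^{-3/8}K .
\end{equation}

Let $\tilde\rho_Y$ be the density of $P_Y\gamma_YP_Y$ and $\rho_Y^\perp$ that of $(1-P_Y)\gamma_Y(1-P_Y)$. Diagonalising $\gamma_Y$ and using the triangle inequality in $\ell^2$, we find
$|\rho_Y^{1/2}-\tilde\rho_Y^{1/2}|\le(\rho_Y^\perp)^{1/2}$ pointwise. Since $\Tr(1-P_Y)\gamma_Y\le1/m$, the first bound in \eqref{eq:HO} gives
\begin{equation}\label{eq:proj}
\|\rho_Y-\tilde\rho_Y\|_2\le\big\|\rho_Y^{1/2}+\tilde\rho_Y^{1/2}\big\|_4\,\|\rho_Y^\perp\|_2^{1/2}\le Cm^{-1/4}K_Y^{1/2}.
\end{equation}
Thus $|I_{W_Y}(\rho_Y)-I_{W_Y}(\tilde\rho_Y)|\le Cm^{-1/4}K_Y$, and \eqref{eq:step1} becomes
\begin{equation}\label{eq:key}
\cE_N^w[\Psi]\ge\E F_Y-Cm^{-1/4}K,\qquad F_Y=\Tr(hP_Y\gamma_YP_Y)+\tfrac12I_{W_Y}(\tilde\rho_Y).
\end{equation}
By \eqref{eq:theta}, $\theta(W_Y)\le\max\{\theta(w),(g_N)_-/a^*\}<1$ for $N$ large. The second bound in \eqref{eq:HO} then shows that
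\begin{equation}\label{eq:Fpos}
F_Y\ge0,\qquad\text{and therefore}\qquad\cE_N^w[\Psi]\ge-Cm^{-1/4}K.
\end{equation}

\medskip
\noindent\textbf{Step 2: general potentials.}
Let $\alpha<\infty$, let $v\in L^1\cap L^{1+\eta}$, and write $v_N=\ell_N^{-2}v(\cdot/\ell_N)$ and $q=(1+\eta)/\eta$. We claim that, for $N$ large and every wavefunction $\Psi$,
\begin{equation}\label{eq:tail}
|\langle v_N(x_1-x_2)\rangle_\Psi|\le C\big(\|v\|_1+\ell_N^{1/q}\|v\|_{1+\eta}\big)K,
\end{equation}
with $C$ depending only on $\alpha$ and $\eta$.

Set $r=\ell_N^3$, a sequence with exponent $3\alpha$. If $c_0>0$ is small, the potential $-c_0U$ is Hartree stable and satisfies \eqref{eq:open} for this exponent. So \eqref{eq:Fpos}, with $h=-\Delta$, yields
\[
\langle U_r(x_1-x_2)\rangle_\Phi\le C\langle1-\Delta_1\rangle_\Phi
\]
for all normalised symmetric $\Phi\in H^1(\R^{2N})$. For $s\in\R^2$ we apply this to
\[
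\Phi=\Big(2^{-N}\sum_{\sigma\in\{0,1\}^N}|\Psi(x_1+\sigma_1s,\dots,x_N+\sigma_Ns)|^2\Big)^{1/2}.
\]
This function is normalised and symmetric, and $\langle1-\Delta_1\rangle_\Phi\le K$ by the diamagnetic and convexity inequalities. Let
\[
\nu(x)=\int|\Psi(x+x_2,x_2,\dots,x_N)|^2\dd x_2\cdots\dd x_N
\]
be the density of $x_1-x_2$. Keeping only the terms with $(\sigma_1,\sigma_2)=(1,0)$, we obtain $(U_r*\nu)(s)\le CK$ for all $s$. Moreover $\|\nabla\sqrt\nu\|_2^2\le K$, again by convexity, so \eqref{eq:transl} gives $\|\nu-U_r*\nu\|_q\le Cr^{1/q}K$. Now \eqref{eq:tail} follows from
\[
\Big|\int v_N\nu\Big|\le\|v\|_1\|U_r*\nu\|_\infty+\ell_N^{-2/q}\|v\|_{1+\eta}\|\nu-U_r*\nu\|_q .
\]

Let $w$ be as in the theorem and put $w'=w\one_{\{|w|\le M,\,|x|\le M\}}$. As $M\to\infty$ we have $w'\to w$ in $L^1$. By \eqref{eq:theta} and \eqref{eq:open}, $w'$ satisfies the hypotheses of Step~1 for $M$ large. Given $\delta>0$, we may fix $M$ so large that $\|w-w'\|_1\le\delta$ and
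\begin{equation}\label{eq:approx}
\cE_N^w[\Psi]\ge\cE_N^{w'}[\Psi]-\delta K
\end{equation}
for all large $N$ and all $\Psi$. In case (i) this follows from \eqref{eq:tail}. In case (ii) it holds because $w\ge w'$ for $M$ large.

\medskip
\noindent\textbf{Step 3: stability.}
By \eqref{eq:Fpos} and \eqref{eq:approx}, we have $\cE_N^w[\Psi]\ge-o(1)K$ uniformly in $\Psi$. For $\xi>0$ small, $w/(1-\xi)$ still satisfies the hypotheses of the theorem. Therefore, for $N$ large,
\[
\cE_N^w[\Psi]=\xi\langle h_1\rangle_\Psi+(1-\xi)\cE_N^{w/(1-\xi)}[\Psi]\ge\frac\xi2\big(\langle h_1\rangle_\Psi-1\big).
\]
The finitely many remaining $N$ are covered by the infinitesimal form boundedness of $w_N$. This proves \eqref{eq:coercive}.

\medskip
\noindent\textbf{Step 4: lower bound on the limit.}
From now on $V$ is trapping, so that $h$ has compact resolvent \cite{AHS}. Let $\Psi_N$ be wavefunctions with $K[\Psi_N]\le C$. By compactness, along a subsequence all the $\gamma^{(j)}_{\Psi_N}$ converge in trace norm. The limits are bosonic states that are consistent under partial traces. The quantum de Finetti theorem (\cite{HM}, see also \cite{LNR14}) states that such a family has the form $\int|u^{\otimes j}\rangle\langle u^{\otimes j}|\dd\mu(u)$, with $\mu$ a Borel probability measure on the unit sphere of $L^2(\R^2)$. So \eqref{eq:BEC} holds, and $\int\langle u,hu\rangle\dd\mu<\infty$ by lower semicontinuity. We show that, along this subsequence,
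\begin{equation}\label{eq:liminf}
\liminf_{N\to\infty}\cE_N^w[\Psi_N]\ge\int\cE^\GP[u]\dd\mu(u).
\end{equation}
By \eqref{eq:approx} and the continuity of $a_\alpha$ in $a$, we may assume that $w$ is as in Step~1.

Fix $\Lambda,\Theta\ge1$, and let $h_\Lambda=h\one_{\{h\le\Lambda\}}$ and $\Omega=\{R_Y\ge m\ell_N,\ K_Y\le\Theta\}$. Markov's inequality and \eqref{eq:R} give
\[
\P(\Omega^c)\le Cm^5\ell_N^2+C\Theta^{-1}=C\Theta^{-1}+o(1).
\]
On $\Omega$, \eqref{eq:transl} implies that for all $r>0$
\begin{equation}\label{eq:smear}
0\le\|\rho_Y\|_2^2-I_{U_r}(\rho_Y)\le Cr^{1/2}\Theta^{5/4}.
\end{equation}
Together with \eqref{eq:R} and \eqref{eq:proj}, this gives $I_{W_Y}(\tilde\rho_Y)=a_\alpha\|\rho_Y\|_2^2+o(1)$, uniformly on $\Omega$. Moreover $hP_Y\ge h_\Lambda$ as soon as $m\ge\Lambda$. Using $F_Y\ge0$ on $\Omega^c$, we deduce from \eqref{eq:key} that
\begin{equation}\label{eq:almost}
\cE_N^w[\Psi_N]\ge\Tr\big(h_\Lambda\gamma_{\Psi_N}^{(1)}\big)+\frac{a_\alpha}2S_N-\frac{C\Lambda}{\Theta}-o(1),\qquad S_N=\E\big[\one_\Omega\|\rho_Y\|_2^2\big].
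\end{equation}

It remains to identify $S_N$. For fixed $r>0$, Lemma~\ref{lem:cond} with the constant family $U_r$, and then \eqref{eq:BEC}, give
\[
\E I_{U_r}(\rho_Y)=\langle U_r(x_1-x_2)\rangle_{\Psi_N}+o(1)\to\cQ_r:=\int I_{U_r}(|u|^2)\dd\mu(u).
\]
By dominated convergence, $\cQ_r\to\cQ:=\int\|u\|_4^4\dd\mu(u)$ as $r\to0$. From \eqref{eq:smear} and $0\le I_{U_r}(\rho_Y)\le Cr^{-2}$ we get
\[
\cQ_r-Cr^{-2}\Theta^{-1}\le\liminf_{N\to\infty}S_N\le\limsup_{N\to\infty}S_N\le\cQ_r+Cr^{1/2}\Theta^{5/4}.
\]
On the right we let $r\to0$ at fixed $\Theta$. On the left we let $\Theta\to\infty$ and then $r\to0$. It follows that $\limsup_N|S_N-\cQ|\to0$ as $\Theta\to\infty$. Taking $N\to\infty$, $\Theta\to\infty$ and $\Lambda\to\infty$ in \eqref{eq:almost}, in this order, proves \eqref{eq:liminf}.

\medskip
\noindent\textbf{Step 5: conclusion.}
For normalised $u\in C_c^\infty(\R^2)$ we have $\limsup e_N\le\cE^\GP[u]$. If $\alpha=0$, this follows by testing with $u^{\otimes N}$. If $\alpha>0$, it follows from Lemma~\ref{lem:trial} with $t=(1+a\alpha/4\pi)^{-1}$, read as $t=0$ in case (ii). By density, $\limsup e_N\le e^\GP$.

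Let $\cE_N^w[\Psi_N]-e_N\to0$. Then $K[\Psi_N]$ is bounded by \eqref{eq:coercive}. By Step~4, every subsequence has a further subsequence along which \eqref{eq:BEC} holds and
\[
e^\GP\ge\limsup e_N\ge\liminf e_N\ge\int\cE^\GP[u]\dd\mu(u)\ge e^\GP .
\]
Hence $e_N\to e^\GP$ and $\mu$ is concentrated on minimisers. If the minimiser is unique up to a phase, the limit in \eqref{eq:BEC} does not depend on the subsequence. \qed

\section{Proof of Theorem~\ref{th:collapse}}\label{sec:collapse}

Write $\cE_N^{0}$ for the functional $\cE_N^w$ with $h$ replaced by $-\Delta$. For real functions, the two differ by the expectation of $(|\mathbf A|^2+V)(x_1)$. Let $\Psi\in H^1$ be real, symmetric, normalised and supported in $B_3^N$. Averaging over the translations of all particles by a common vector in $B_1$, we obtain
\begin{equation}\label{eq:free}
e_N\le\cE_N^0[\Psi]+\frac1\pi\int_{B_4}(|\mathbf A|^2+V)=\cE_N^0[\Psi]+C .
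\end{equation}

\begin{proof}[Proof of \textup{(a)}]
Let $\cH[u]=\|\nabla u\|_2^2+\frac12I_w(u^2)$ for real $u$. If $\theta(w)>1$, there is a real normalised $u\in C_c^\infty$ with $\cH[u]<0$. Inserting $(\ell_N^{-1}u(\cdot/\ell_N))^{\otimes N}$ in \eqref{eq:free} gives $e_N\le-c\ell_N^{-2}+C$.

Now let $\theta(w)=1$ and $a>-a^*$, so that
\begin{equation}\label{eq:crit}
\cH[u]\ge(1-\|u\|_2^2)\|\nabla u\|_2^2 .
\end{equation}
We first show that the supremum defining $\theta(w)$ is attained. Let $u_j\ge0$ be a normalised optimising sequence and $\tau_j=\|\nabla u_j\|_2^2$. By \eqref{eq:transl},
\[
|I_w(u_j^2)|\le C\tau_j^{1/(1+\eta)},\qquad\big|I_w(u_j^2)-a\|u_j\|_4^4\big|\le C\tau_j\int|w(s)|\min\{1,|s|^{1/2}\tau_j^{1/4}\}\dd s .
\]
The first estimate shows that $\tau_j$ is bounded. The second shows that $\tau_j$ stays away from zero, for otherwise $1\le a_-/a^*$. Hence $\cH[u_j]\to0$ and $\|u_j\|_4\ge c$. By Lions' lemma \cite[Lemma I.1]{L}, after translations and extraction, $u_j\rightharpoonup u\ne0$ in $H^1$.

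Put $v_j=u_j-u$. Local compactness gives $uv_j\to0$ strongly and $v_j^2\rightharpoonup0$ weakly in $L^2$, whence
\[
\cH[u_j]=\cH[u]+\cH[v_j]+o(1).
\]
Since $\|v_j\|_2^2\to1-\|u\|_2^2<1$, \eqref{eq:crit} gives $\cH[v_j]\ge0$ for large $j$. So $\cH[u]\le0$, and \eqref{eq:crit} forces $\|u\|_2=1$ and $\cH[u]=0$. Thus $u$ minimises $\cH$ on the unit sphere and solves
\[
-\Delta u+(w*u^2)u=-\|\nabla u\|_2^2\,u .
\]
The potential $w*u^2$ is continuous and vanishes at infinity, and the eigenvalue is negative. Hence $e^{c|x|}u\in H^1$ for some $c>0$ \cite{A}. Let $\varphi_N$ be the normalisation of $\chi(\ell_N\cdot)u$. As $N\ell_N^2\to0$, we have $\cH[\varphi_N]\le Ce^{-c/\ell_N}=o(1/N)$.

We gain energy by removing the centre-of-mass motion from $\Phi=(\ell_N^{-1}\varphi_N(\cdot/\ell_N))^{\otimes N}$, which is supported in $B_1^N$. In the coordinates $\bar x=N^{-1}\sum_ix_i$ and $y=(x_i-\bar x)_i$, the Hamiltonian without external fields is $-N^{-1}\Delta_{\bar x}+H_{\mathrm{rel}}$, where $H_{\mathrm{rel}}$ acts only on $y$. Since $\int\varphi_N\nabla\varphi_N=0$,
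\[
\langle H_{\mathrm{rel}}\rangle_\Phi=\ell_N^{-2}\big(N\cH[\varphi_N]-\|\nabla\varphi_N\|_2^2\big)\le-c\ell_N^{-2}.
\]
By Fubini's theorem, some non-zero slice $\psi=\Phi(\bar x_0,\cdot)\in H^1$ has Rayleigh quotient at most $-c\ell_N^{-2}$ for $H_{\mathrm{rel}}$. The function $\chi(\bar x)\psi(y)$ is real, symmetric and supported in $B_3^N$. After normalising it, \eqref{eq:free} gives $e_N\le-c(N\ell_N^2)^{-1}+C\to-\infty$.
\end{proof}

\begin{proof}[Proof of \textup{(b)}]
Here $a<0$. If $a<-a^*$, then $\theta(w)>1$ and (a) applies, so we may assume $\ac\ge0$. Let $0<\tau<\alpha-\ac$. The ranges $\ell_N'=e^{\tau N}\ell_N$ have exponent $\alpha'=\alpha-\tau>\ac$. The infimum over $t$ of $at^2+4\pi(1-t)^2/\alpha'$ equals $a_{\alpha'}$ if $1+a\alpha'/4\pi>0$, and $-\infty$ otherwise. In both cases it is smaller than $-a^*$.

As \eqref{eq:GN} is sharp, we can therefore choose $t$ and a real $u\in C_c^\infty(B_1)$ for which the limit in Lemma~\ref{lem:trial}, with $h=-\Delta$ and the ranges $\ell_N'$, is negative. Contracting these trial states by the factor $e^{-\tau N}$ and using \eqref{eq:free}, we find for $N$ large
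\[
e_N\le-ce^{2\tau N}+C .
\]
This proves $e_N\to-\infty$ and $\liminf N^{-1}\log|e_N|\ge2(\alpha-\ac)$.

If $\theta(w)<1$, then $\ac>0$. For $\alpha<\infty$, take $\alpha-\ac<\tau<\alpha$. Theorem~\ref{th:main} applies to $h=-\Delta$ and the ranges $e^{\tau N}\ell_N$. By the diamagnetic inequality and scaling, $e_N\ge\inf\cE_N^0\ge-Ce^{2\tau N}$. Letting $\tau\downarrow\alpha-\ac$ gives the matching bound.
\end{proof}

\begin{proof}[Proof of \textup{(c)}]
Sufficiency is Theorem~\ref{th:main}, and $\alpha>\ac$ is ruled out by (b). Suppose that $\alpha=\ac$. By (b), there are increasing integers $N_j\ge j^2$ such that the range $e^{-(\ac+1/j)N}$ gives $e_N\le-j$ for all $N\ge N_j$. Using this range for $N_j\le N<N_{j+1}$ produces an unstable sequence $\ell_N\to0$ with exponent $\ac$. Finally, suppose that $\alpha<\ac$ and $\theta(w)\ge1$. Then $a>-a^*$, and (a) applies to $\ell_N=N^{-1}e^{-\alpha N}$.
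\end{proof}

\section{Scattering estimate and other results}\label{sec:aux}

\begin{proof}[Proof of Proposition~\ref{prop:dyson}]
Write $\ell=\ell_N$ and $\lambda=\frac1{2(n-1)}$, and let $w$ be supported in $B_{r_0}$, $r_0\ge1$. All estimates below are uniform in $n$ and $R$.

We first construct the scattering solution. With $G=\frac1{2\pi}\log|\cdot|$, the map $f\mapsto G*(wf)$ is bounded on $L^\infty(B_{r_0})$. For $N$ large, the equation
\[
f=1+\lambda\,G*(wf)
\]
therefore has a solution $f=1+O(\lambda)$ on $B_{r_0}$. The same formula extends $f$ to a $C^1$ function on $\R^2$ with $\Delta f=\lambda wf$. Let $b=\int wf=a+O(\lambda)$ and $\tau(x)=\frac\lambda{2\pi}\max(\log|x|,0)$. Expanding $G$ and $\nabla G$, we get
\[
f=1+b\tau+O(\lambda),\qquad|\nabla f(x)|\le\frac{C\lambda}{1+|x|}\qquad\text{on }\R^2,
\]
and $2\pi\,x\cdot\nabla f(x)=\lambda\big(b+O(|x|^{-1})\big)$ for $|x|\ge2r_0$.

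We claim that there are $c>0$ and $g_N\to a_\alpha$ such that, for $N$ large,
\begin{equation}\label{eq:f}
f(x)\ge c\quad\text{if }|x|\le\frac1\ell,\qquad\frac{2\pi\,x\cdot\nabla f(x)}{\lambda f(x)}\ge g_N\quad\text{if }\frac m2\le|x|\le\frac1\ell .
\end{equation}
In case (i), for $|x|\le1/\ell$ we have $0\le\tau\le\alpha/4\pi+o(1)$ and $f=1+a\tau+o(1)$. The first bound follows from $1+a\alpha/4\pi>0$. The quotient in \eqref{eq:f} equals $a/(1+a\tau)+o(1)$, and $a/(1+a\tau)$ is non-increasing in $\tau$, which gives the second bound. In case (ii) we have $b\to a>0$, so $f\ge1-O(\lambda)$ and we can take $g_N=0$.

On $B_1$, let $z_0(x)=\lambda^{-1}\nabla_x\log f(x/\ell)$. This bounded vector field satisfies
\[
\dv z_0+\lambda|z_0|^2=w_N,\qquad|z_0(x)|\le C/|x| .
\]
Put $\zeta=\chi(\cdot/R)$ and $z=\zeta z_0$, extended by zero. Since $R\ge m\ell$, we have $\zeta=1$ on the support of $w_N$. Hence, by \eqref{eq:f},
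\begin{equation}\label{eq:riccati}
w_N-\dv z-\lambda|z|^2=-\nabla\zeta\cdot z_0+\lambda\zeta(1-\zeta)|z_0|^2\ge2\pi(x\cdot z_0)\,U_R\ge g_NU_R .
\end{equation}

We now complete a square. Let $z_{1j}=z(x_1-x_j)$, $Z=\lambda\sum_{j=2}^nz_{1j}$ and $\Xi=D_1P_1\Phi$. As $V\ge0$,
\[
\langle h_1(1-P_1)\rangle_\Phi\ge\|D_1\Phi-\Xi\|_2^2\ge2\Re\langle Z\Phi,D_1\Phi-\Xi\rangle-\|Z\Phi\|_2^2 .
\]
The field $Z$ and its divergence in $x_1$ are bounded, and $2\Re(\overline\Phi D_1\Phi)=\nabla_1|\Phi|^2\in L^1$. We integrate by parts, and use the symmetry of $\Phi$ and $\lambda(n-1)=1/2$, to obtain
\begin{equation}\label{eq:square}
\langle h_1(1-P_1)\rangle_\Phi\ge-\frac12\big\langle(\dv z+\lambda|z|^2)(x_1-x_2)\big\rangle_\Phi-\frac14\big\langle|z_{12}||z_{13}|\big\rangle_\Phi-|\langle z_{12}\Phi,\Xi\rangle| .
\end{equation}

It remains to bound the last two terms. From $|z(x)|\le C|x|^{-1}\one_{\{|x|<R\}}$ we get
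\[
|z_{12}||z_{13}|\le CT_{123}\one_{\{T_{123}>R^{-2}\}}\qquad\text{and}\qquad\|z\|_{4/3}\le CR^{1/2}.
\]
Use $\|u\|_8\le C\|u\|_2^{1/4}\|Du\|_2^{3/4}$ in the variable $x_2$, and then H\"older's inequality in the other variables. For scalar or vector-valued $F$, this gives
\[
\int|z_{12}||F|^2\le CR^{1/2}\|F\|_2^{1/2}\|D_2F\|_2^{3/2}.
\]
With $K=K[\Phi]$, we have $\|D_2\Phi\|_2^2\le K$ and $\|\Xi\|_2^2\le K$. Since $\|DP\|_{\mathrm{op}}\le L^{1/2}$, we also have $\|D_2\Xi\|_2^2\le LK$. The Cauchy--Schwarz inequality then yields
\[
|\langle z_{12}\Phi,\Xi\rangle|\le C\big(R^{1/2}K^{3/4}\big)^{1/2}\big(R^{1/2}L^{3/4}K\big)^{1/2}=CR^{1/2}L^{3/8}K^{7/8}.
\]
We conclude by adding $\langle h_1P_1+\frac12w_N(x_1-x_2)\rangle_\Phi$ to both sides of \eqref{eq:square} and using \eqref{eq:riccati}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:cond}]
The function $\rho_k=\rho_{Y_k}$ is the conditional density of $x_1$ given $Y_k$. By \eqref{eq:HO}, $\E\|\rho_k\|_2^2\le CK$ for all $k\le N-1$. So $(\rho_k)_k$ is a square-integrable martingale with values in $L^2(\R^2)$. Its increments are orthogonal, and hence
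\[
\sum_{k=1}^{N-2}\E\|\rho_{k+1}-\rho_k\|_2^2\le CK .
\]
The interval $[m,2\sqrt N]$ contains at least $\sqrt N/2$ integers, so one of them satisfies $\E\|\rho_{k+1}-\rho_k\|_2^2\le CKN^{-1/2}$. For this $k$, let $Y=Y_k$ and $n=N-k$. Then $Y_{k+1}=(x_n,Y)$, and $x_n$ has conditional density $\rho_k$ given $Y$. By symmetry we may replace $x_2$ by $x_n$, and the quantity to be bounded becomes
\[
\Big|\E\int W_Y(x-x_n)\big(\rho_{k+1}(x)-\rho_k(x)\big)\dd x\Big|\le\big(\E\|W_Y\|_2^2\big)^{1/2}\big(\E\|\rho_{k+1}-\rho_k\|_2^2\big)^{1/2}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:trial}]
Let $R=N^{-4}$. As $\alpha>0$, we have $N\ell_N<R$ for $N$ large. Let $\omega$ be the continuous radial function that equals $t-1$ for $|x|\le N\ell_N$, vanishes for $|x|\ge R$, and is affine in $\log|x|$ in between. Then $\|\omega\|_\infty\le C$ and $\|\nabla\omega\|_1\le CR$. Tested against bounded continuous functions,
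\begin{equation}\label{eq:omega}
(N-1)|\nabla\omega|^2\to\frac{2\pi(1-t)^2}\alpha\,\delta_0,\qquad w_N(1+\omega)^2\to at^2\delta_0 .
\end{equation}
We take $\Psi=Ju^{\otimes N}$, where $J=1+\sum_{i<j}\omega(x_i-x_j)$. Note that $|J|\le CN^2$.

Let $\E_u$ be the expectation for independent points with density $|u|^2$. Given $x_1$ and $x_2$, the probability that some pair other than $\{1,2\}$ is at distance less than $R$ is at most $CN^2R^2$. Since $N^6R^2=N^{-2}$, we have uniformly in $x_1,x_2$
\[
\E_u[J^2\,|\,x_1,x_2]=(1+\omega(x_1-x_2))^2+O(N^{-2}),\qquad\E_u[J^2\,|\,x_1]=1+O(N^{-2}).
\]
It follows that $\|\Psi\|_2\to1$ and, by \eqref{eq:omega}, that $\langle\Psi,w_N(x_1-x_2)\Psi\rangle\to at^2\|u\|_4^4$.

For the one-body energy we expand $D_1\Psi=JD_1u^{\otimes N}+u^{\otimes N}\nabla_1J$. The square of the first term, together with the contribution of $V$, tends to $\langle u,hu\rangle$. The cross term is at most $CN^3\|\nabla\omega\|_1=O(N^{-1})$. The square of the second term is
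\[
\E_u|\nabla_1J|^2=(N-1)I_{|\nabla\omega|^2}(|u|^2)+O\big(N^2\|\nabla\omega\|_1^2\big)\to\frac{2\pi(1-t)^2}\alpha\|u\|_4^4 .
\]
Normalising $\Psi$ proves the lemma.
\end{proof}

\section{Proof of the main technical estimate: Lemma~\ref{lem:three}}\label{sec:three}

The proof combines a Hardy-type inequality, whose constant grows only like the square root of the number of centres, with a counting argument based on the symmetry of $|\Psi|^2$.

\begin{proof}[Proof of Lemma~\ref{lem:three}]
Let $|p|=\sqrt{-\Delta}$ on $\R^2$, and recall Kato's inequality $|x|^{-1}\le C|p|$ \cite{H}. Let $S\subset\R^2$ consist of at most $k$ points. The set $\{\dist(\cdot,S)<r\}$ has area at most $k\pi r^2$, so the symmetric decreasing rearrangement of $\dist(\cdot,S)^{-1}$ is at most $\sqrt k/|x|$. By the rearrangement inequalities \cite[Theorem 3.4 and Lemma 7.17]{LL},
\[
\int\frac{|u(x)|^2}{\dist(x,S)}\dd x\le\sqrt k\int\frac{|u^*(x)|^2}{|x|}\dd x\le C\sqrt k\,\langle u^*,|p|u^*\rangle\le C\sqrt k\,\langle u,|p|u\rangle .
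\]
For $F\in H^1(\R^4)$ we apply Kato's inequality in $y$ and then the last bound in $x$:
\begin{equation}\label{eq:hardy}
\iint\frac{|F(x,y)|^2}{|x-y|\dist(x,S)}\dd x\dd y\le C\sqrt k\,\big\||p_x|^{1/2}|p_y|^{1/2}F\big\|_2^2\le C\sqrt k\,\|\nabla F\|_2^2 .
\end{equation}
The triangle inequality $|x_j-x_l|\le|x_i-x_j|+|x_i-x_l|$ shows that the first term of $T_{ijl}$ is at most the sum of the other two. Thus
\[
T_{ijl}\le\frac2{|x_j-x_l|}\Big(\frac1{|x_j-x_i|}+\frac1{|x_l-x_i|}\Big).
\]
Let $\mathcal I$ be a set of indices not containing $j$ or $l$. Apply \eqref{eq:hardy} to $|\Psi|$ as a function of $(x_j,x_l)$, with the other variables frozen and $S=\{x_i:i\in\mathcal I\}$. By the diamagnetic inequality,
\begin{equation}\label{eq:max}
\E\max_{i\in\mathcal I}T_{ijl}\le C|\mathcal I|^{1/2}K .
\end{equation}
In particular $\E T_{123}\le CK$, which gives $\E\cT\le Cm^3K$.

For the second bound, consider the triples contained in
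\[
\mathcal M=\{1,2,3\}\cup\{N-m+1,\dots,N\}.
\]
Call a triple $\sigma\subset\mathcal M$ \emph{dominant} if $T_\sigma>T_{\sigma'}$ for every triple $\sigma'\subset\mathcal M\setminus\sigma$. The event $\{T_{123}>\cT\}$ says exactly that $\{1,2,3\}$ is dominant. For a given configuration, let $\sigma_0\subset\mathcal M$ be a triple at which $T_\sigma$ is largest. Every dominant triple intersects $\sigma_0$, and hence
\[
\sum_{\sigma\text{ dominant}}T_\sigma\le\sum_{i\in\sigma_0}\ \sum_{\{j,l\}\subset\mathcal M\setminus\{i\}}T_{ijl}\le3\sum_{\{j,l\}\subset\mathcal M}\ \max_{i\in\mathcal M\setminus\{j,l\}}T_{ijl}.
\]
We take the expectation, using the symmetry of $|\Psi|^2$ on the left and \eqref{eq:max} on the right:
\[
\binom{m+3}3\,\E\big[T_{123}\one_{\{T_{123}>\cT\}}\big]\le C\binom{m+3}2\sqrt{m+1}\,K .
\]
Dividing by $\binom{m+3}{3}$ completes the proof.
\end{proof}

\end{document}
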